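# A Riemann–Roch formula for étale sheaves with clean ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Abbes and Saito which expresses the characteristic class of an étale sheaf with clean ramification as the intersection of its logarithmic characteristic cycle with the zero section. The result holds in every rank and dimension, without properness assumption. It was known for isoclinic sheaves. We deduce a closed formula for the Euler–Poincaré characteristic of a clean $\ell$-adic sheaf in terms of its slopes. The proof rests on a vanishing theorem for clean sheaves, which lifts the characteristic class to a cycle on the logarithmic cotangent bundle.

**Contents.** 1. Geometric and ramification-theoretic preparations. 2. A vanishing theorem for clean sheaves. 3. Characteristic class and logarithmic diagonal. 4. Localization in the logarithmic cotangent bundle. 5. Computation of the multiplicities. 6. Formula for the Euler–Poincaré characteristic.

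---

This paper proves the higher-dimensional Grothendieck–Ogg–Shafarevich formula conjectured by Abbes and Saito in [AS11].

Let $k$ be a perfect field of characteristic $p>0$. Let $X$ be a smooth separated $k$-scheme of finite type and pure dimension $d$. Let $D$ be a simple normal crossing divisor with complement $j:U\to X$. Let $\Lambda$ be a finite local $\mathbb Z_\ell$-algebra with $\ell\ne p$, and let $F$ be a locally constant constructible sheaf of free $\Lambda$-modules on $U$. The *characteristic class* $C(j_!F)\in H^{2d}(X,\Lambda(d))$ was defined in [AS07]. When $X$ is proper, its trace is the Euler–Poincaré characteristic of $F$. For a curve, this class is computed by the rank and the Swan conductors.

In higher dimension, the ramification at a generic point of $D$ is described by slopes and by logarithmic differential forms, the refined Swan conductors. These data define a cycle $CC(F)$ on the logarithmic cotangent bundle $T^*X(\log D)$. One can expect $CC(F)$ to compute $C(j_!F)$ only when the generic points control the ramification everywhere. This condition is *cleanliness*. It was introduced by Kato in rank one [Kat94], by Saito for *isoclinic* sheaves, which have a single slope along each component of $D$ [Sai09], and by Abbes and Saito in general. A sheaf is clean if it is étale locally a direct sum of isoclinic clean sheaves. Our main result is Conjecture 1.13 of [AS11].

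**Theorem 0.1.** *Assume that $F$ is clean along $D$. Let $\sigma$ be the zero section of $T^*X(\log D)$. Then*
$$C(j_!F)=(CC(F),[\sigma])\quad\text{in } H^{2d}(X,\Lambda(d)).$$

See Definition 1.2 and Remark 1.3 for the normalization of $CC(F)$.

The isoclinic case is a theorem of Saito [Sai09, 3.7]. It does not yield the general case by additivity, because the local decompositions need not glue and an equality in $H^{2d}(X,\Lambda(d))$ cannot be checked locally.

There is also a characteristic cycle on the ordinary cotangent bundle, defined for every constructible sheaf [Sai17b]. It computes the characteristic class, by Yang–Zhao [YZ25] in the quasi-projective case and Saito–Xiong–Yang [SXY26] in general. That cycle is defined through vanishing cycles and has components over the special points of $D$. To our knowledge, its comparison with the logarithmic cycle of a clean sheaf at those points is available only in rank one and codimension two, by work of Yatagawa [Yat22]. Our proof does not use these results.

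The right-hand side of Theorem 0.1 depends only on the slopes. Assume that $k$ is algebraically closed, and let $D_1,\dots,D_n$ be the components of $D$. Let $\alpha\in\mathbb N^n$ be nonzero, with support $I$. Let $Z$ be a connected component of $D_I=\bigcap_{i\in I}D_i$. Near a point of $Z$, write $F=\bigoplus F_a$ with $F_a$ isoclinic of slope $r_{a,i}$ along $D_i$, and put
$$s_Z(\alpha)=\sum_a \operatorname{rk}F_a\cdot\prod_{i\in I}r_{a,i}^{\alpha_i}.$$

**Theorem 0.2.** *Assume that $k$ is algebraically closed and $X$ is proper. Let $F$ be a lisse sheaf of free modules over the ring of integers of a finite extension of $\mathbb Q_\ell$, whose reductions modulo the powers of $\ell$ are clean. Put $c_i=c_i(\Omega^1_X(\log D))$. Then*
$$(-1)^d\chi_c(U,F)=\operatorname{rk}F\cdot\deg c_d+\sum_{1\le|\alpha|\le d}\frac{|\alpha|!}{\alpha!}\sum_Z s_Z(\alpha)\,\deg\Big(c_{d-|\alpha|}\prod_{i\in I}D_i^{\alpha_i-1}\cap[Z]\Big).$$

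Let us describe the proof of Theorem 0.1. We first show that the direct images and nearby cycles of an isoclinic clean sheaf vanish along its wild locus, in every family transversal to its refined Swan conductors. This expresses $C(j_!F)$ through a class supported on the diagonal of the logarithmic self-product of $X$. Next, a logarithmic covector defines a function vanishing on this diagonal. The vanishing cycles of the universal such function lift $C(j_!F)$ to a class on $T^*X(\log D)$ supported in codimension $d$. This class is a cycle, so it can be computed at the generic points of $D$, where gluing is no longer an issue.

The use of a logarithmic blow-up to compute the characteristic class comes from [AS07]. Lifting that class to a cotangent bundle goes back to Kashiwara and Schapira [KS90]. Non-logarithmic étale versions, built with the Fourier transform, appear in [Sai26] and [SXY26]. Our construction is closer to the non-acyclicity classes of [YZ25]. The last step of our local computation adapts Saito's argument for the isoclinic case.

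Section 1 collects the facts we need from ramification theory. Section 2 proves the vanishing theorem. Section 3 transfers the characteristic class to the logarithmic diagonal, and Section 4 lifts it to a cycle. Section 5 identifies this cycle with $CC(F)$. Section 6 proves Theorem 0.2.

## 1. Geometric and ramification-theoretic preparations

### 1.1. Conventions

As in [AS11], we fix a nontrivial character $\psi:\mathbb F_p\to\Lambda^\times$, enlarging $\Lambda$ if necessary. We write $\mathcal L_\psi(\omega)$ for the Artin–Schreier sheaf of a function $\omega$. Assertions about stalks and cycles will be checked over an algebraic closure of $k$ without further mention.

Put $\Omega=\Omega^1_X(\log D)$. Let $T^*$ be the vector bundle whose sections are those of $\Omega$, and let $T_x$ be the dual of its fibre at a geometric point $x$. In every scheme below, $j$ denotes the inclusion of the locus where the boundary equations are invertible. The functor $j_*$ is not derived.

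A *chart* is a smooth morphism $t=(t_1,\dots,t_n):X\to\mathbb A^n$ such that the components of $D$ are the divisors $D_i=\{t_i=0\}$. Charts exist locally.

We use semi-purity [SGA4½, Cycle] in the following form. If $Z$ is closed of codimension at least $d$ in a smooth scheme $B$, then $H^{2d}_Z(B,\Lambda(d))$ is the group of codimension $d$ cycles of $B$ with support in $Z$ and coefficients in $\Lambda$. Cycle classes are compatible with pull-back.

### 1.2. Logarithmic products

Let $g:P^+\to X\times X$ be the universal morphism on which $p_2^*D_i\le p_1^*D_i$ for every $i$. In a chart,
$$P^+=\{(x,x',w)\in X\times X\times\mathbb A^n : t_i(x)=w_i\,t_i(x')\}.$$
The *logarithmic product* $P\subset P^+$ is the locus where the $w_i$ are invertible. It contains $U\times U$, and its projections $p_1,p_2$ to $X$ are smooth. The diagonal lifts to $\delta:X\to P$, with conormal sheaf $\Omega$.

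### 1.3. The characteristic class

Put $H=\mathcal Hom(p_2^*F,p_1^*F)$ on $U\times U$. Let $\Delta$ be the diagonal of $X\times X$. By [SGA5, III] and [AS07], the complex $\mathcal K=R\mathcal Hom(p_2^*j_!F,p_1^!j_!F)$ satisfies
$$\mathcal K\simeq(j\times1)_!R(1\times j)_*H(d)[2d],\qquad H^0_\Delta(X\times X,\mathcal K)=\operatorname{End}(j_!F).$$
Over $U\times U$, the identity corresponds to $\mathrm{id}\cup[\Delta]$. The class $C(j_!F)$ is the image of the identity under restriction to $\Delta$, followed by the trace
$$\Delta^*\mathcal K=j_!\mathcal End(F)(d)[2d]\longrightarrow\Lambda(d)[2d].$$

### 1.4. Dilatations

Let $W\to Y$ be smooth and let $\varpi$ be a function on $Y$. We denote by $Q(W/Y,\varpi)$ the deformation to the normal cone of the diagonal of $W\times_YW$, with the deformation parameter specialized to $\varpi$. If $\varpi$ is not a zero divisor, this is the dilatation obtained by adjoining $\mathcal I/\varpi$, where $\mathcal I$ is the ideal of the diagonal.

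It has two smooth projections $q_1,q_2$ to $W$ with a common section $\varepsilon$, and it is functorial in $W/Y$. Where $\varpi$ is invertible, it equals $W\times_YW$. Above a point $w$ where $\varpi$ vanishes, both projections have the same fibre, the tangent space $T_w(W/Y)$.

### 1.5. Clean sheaves and their characteristic cycle

Let $\xi_i$ be the generic point of $D_i$, with residue field $\kappa_i$. Under the wild inertia group at $\xi_i$, the stalk of $F$ is the sum of a tame part, of slope $0$, and of summands $M_\chi$. Here $\chi$ is a nontrivial character of the graded piece of the logarithmic ramification filtration of index $r_\chi\in\mathbb Q_{>0}$, the *slope* of $\chi$. The refined Swan conductor of $\chi$ is a nonzero element
$$\operatorname{rsw}(\chi)\in t_i^{-r_\chi}\,\Omega\otimes\overline\kappa_i,$$
whose formation is Galois equivariant [AS11, 1.10]. It spans a line $L_\chi$ in $T^*\otimes\overline\kappa_i$. An isoclinic sheaf with slope $r_i$ at $\xi_i$ has *conductor* $R=\sum r_iD_i$.

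We recall the following from [AS11, 1.7 and 1.9]. For an effective rational divisor $R$ supported on $D$, there is a dilatation $P^{(R)}$ of $P$ along $\delta$ of thickening $R$. The ramification of $F$ is *bounded by $R+$* if the restriction of $j_*H$ to the diagonal of $P^{(R)}$ is $j_*\mathcal End(F)$. This property is stable under log smooth pull-back.

Suppose that it holds and that $R$ is integral. Then $P^{(R)}\times_XR$ is a vector bundle over $R$. The Fourier transform of the restriction of $j_*H$ to this bundle has closed support, finite over $R$. This is the *Fourier dual support*. For an isoclinic sheaf of conductor $R$, its generic fibres consist of the refined Swan conductors, up to a sign convention and compatibly with log smooth pull-back. This is the geometric description of $\operatorname{rsw}$ given in [Sai09, §§1.3, 1.4, 2.3] and [AS11, §§6, 8].

**Definition 1.1** ([AS11, 1.11]). An isoclinic sheaf with conductor $R$ is *clean* if:

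1. its ramification is bounded by $R+$;
2. after one, or equivalently every, faithfully flat log smooth base change making $R$ integral, its Fourier dual support does not meet the zero section.

A sheaf is *clean* if it is, étale locally on $X$, a direct sum of isoclinic clean sheaves.

Boundedness is an open condition and refined Swan conductors are nonzero. Hence an isoclinic sheaf is clean near the generic points of $D$.

**Definition 1.2.** Let $\kappa'/\kappa_i$ be a finite extension over which $L_\chi$ is defined. Let $[L_\chi]$ be the closure of the push-forward of this line to $T^*$, divided by $[\kappa':\kappa_i]$. Put
$$CC_i(F)=\sum_\chi r_\chi\operatorname{rk}(M_\chi)[L_\chi],\qquad CC(F)=(-1)^d\Big(\operatorname{rk}F\cdot[\sigma]+\sum_iCC_i(F)\Big).$$

This cycle has coefficients in $\mathbb Z[1/p]$ by [AS11, 1.12]. It is additive in $F$ and commutes with étale localization.

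**Remark 1.3.** In [AS11, 1.12] the cycle is printed as $\operatorname{rk}F\cdot[\sigma]-\sum CC_i(F)$, on $\mathbf V(\Omega)$. We use the bundle of logarithmic forms and the signs of [Sai09, 3.6] and [Hu14, 1.2]. These are the conventions of Saito's theorem, which the conjecture extends.

### 1.6. A relative form of cleanliness

Fix a chart. Let $G$ be isoclinic and clean, with conductor $R=\sum r_iD_i$. Choose integers $m_i\ge1$ with $m_ir_i\in\mathbb Z$, and with $m_i=1$ whenever $r_i=0$. Put
$$X'=\{(x,u,s)\in X\times\mathbb G_m^n\times\mathbb A^n: t_i(x)=u_is_i^{m_i}\},\qquad \varpi=\prod s_i^{m_ir_i}.$$
The morphism $X'\to X$ is faithfully flat and log smooth. The morphism $s:X'\to\mathbb A^n$ is smooth, and $d\log t_i\mapsto d\log u_i$ identifies the pull-back of $\Omega$ with $\Omega^1_{X'/\mathbb A^n}$. Put
$$Q=Q(X'/\mathbb A^n,\varpi),\qquad \mathcal A=j_*\mathcal Hom(q_2^*G,q_1^*G).$$

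**Proposition 1.4.** *The identity of $G$ extends to a section $e$ of $\varepsilon^*\mathcal A$. There is a closed subset $\Sigma$ of $T^*\times_X\{\varpi=0\}$, finite over $\{\varpi=0\}\subset X'$ and disjoint from the zero section, with the following properties. Let $x'$ be a geometric point of $\{\varpi=0\}$, with image $x$ in $X$.*

1. *The restriction of $\mathcal A$ to the fibre $T_x$ of $Q$ above $x'$ is a direct sum of sheaves $N\otimes\mathcal L_\psi(\omega)$, with $\omega\in\Sigma_{x'}$ and $N$ a $\Lambda$-module.*
2. *The union of the lines spanned by $\Sigma_{x'}$ depends only on $x$. These unions are the fibres of a closed conical subset $L(G)\subset T^*$ of dimension at most $d$.*
3. *If $x$ lies above $\xi_i$ and $u(x')=1$, then $\Sigma_{x'}$ is, up to sign, the set of forms $t^R\operatorname{rsw}(\chi)$.*

*The dual $G^\vee$ has the same properties, with the same conical subset.*

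*Proof.* The torus $\mathbb G_m^n$ acts on $X'$ over $X$ by $\lambda\cdot(u_i,s_i)=(\lambda_i^{-m_i}u_i,\lambda_is_i)$. The map
$$(x_1',x_2')\longmapsto\big((\lambda^{-1}x_1',x_2'),\lambda\big),\qquad\lambda=s(x_1')/s(x_2'),$$
identifies the logarithmic product of $X'$ with $(X'\times_{\mathbb A^n}X')\times\mathbb G_m^n$. The sheaf $\mathcal Hom(p_2^*G,p_1^*G)$ comes from the first factor. Hence the dilatation of Definition 1.1 is smooth and surjective over $Q$, and the direct image of this sheaf is the pull-back of $\mathcal A$. On the fibres above $\varpi=0$, the map to $Q$ is a linear surjection.

Boundedness therefore gives $e$. The Fourier dual support is that of $\mathcal A$, and Fourier inversion gives $\Sigma$ and (1).

The torus acts on $Q$ and on $\mathcal A$, and it multiplies $\varpi$ by a character. It thus preserves $\Sigma$ up to scaling by this character. It is transitive on the geometric fibres of $X'\to X$. This proves the first assertion of (2), and reduces (3) to the description of the generic fibres recalled in §1.5. Finally, $L(G)$ is the image of the cone over the restriction of $\Sigma$ to $\{u=1\}$, and $\{u=1\}$ is finite over $X$.

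For the dual, exchange $q_1$ and $q_2$. This acts by $-1$ on $T_x$. ∎

## 2. A vanishing theorem for clean sheaves

We keep the notation of §1.6.

### 2.1. Transports

The sheaf $\mathcal A$ identifies the stalks of $G$ at nearby points. We record this structure in a form which survives direct images.

**Definition 2.1.** Let $W$ be a scheme over a base $B$. A *correspondence* on $W$ over $B$ consists of two smooth $B$-morphisms $q_1,q_2:E\to W$ with a common section $\varepsilon$, and of a morphism $c:E\to Q$ such that $c\varepsilon$ factors through the diagonal of $Q$.

A *transport* on a sheaf $\mathcal N$ on $W$ is a pairing
$$c^*\mathcal A\otimes q_2^*\mathcal N\longrightarrow q_1^*\mathcal N$$
such that, along $\varepsilon$, the section $e$ acts as the identity of $\mathcal N$.

Here is the basic example. Let $f:W\to X$ be such that $fq_1$ and $fq_2$ are the composites of $c$ with the two projections $Q\to X$. Assume that $f(W)\subset U$. Then evaluation is a transport on $f^*G\otimes\mathcal G$, for every sheaf $\mathcal G$ pulled back from $B$.

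**Lemma 2.2.** *Let $g:B_1\to B$ be a morphism. Let $\mathcal N$ be a sheaf on $W\times_BB_1$ with a transport for $E\times_BB_1$. Then every $R^ig_*\mathcal N$ has a transport. So does $g_!\mathcal N$ if $g$ is an open immersion.*

*Proof.* By smooth base change, $q_1^*$ and $q_2^*$ commute with $R^ig_*$. We use the composite
$$c^*\mathcal A\otimes R^ig_*q_2^*\mathcal N\to R^ig_*(g^*c^*\mathcal A\otimes q_2^*\mathcal N)\to R^ig_*q_1^*\mathcal N.$$
For $a=1,2$, the base change map $\varepsilon^*R^ig_*q_a^*\mathcal N\to R^ig_*\mathcal N$ is inverse to the restriction of the smooth base change isomorphism. It is compatible with the pairing, so $e$ acts as the identity. The case of $g_!$ follows from the projection formula. ∎

**Lemma 2.3.** *Let $V$ be a vector space over an algebraically closed field of characteristic $p$. Let $\mathcal B$ be a direct sum of sheaves $N'\otimes\mathcal L_\psi(\omega)$ on $V$, for nonzero linear forms $\omega$. Let $N$ be a constant sheaf with a pairing $\mathcal B\otimes N\to N$. If some element of $\mathcal B_0$ acts as the identity, then $N=0$.*

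*Proof.* Since $1-\psi(1)$ is invertible, every morphism from $\mathcal B$ to a constant sheaf is zero. Hence the pairing is zero. ∎

### 2.2. Vanishing of direct images

**Definition 2.4.** A *logarithmic family* consists of a smooth morphism $W\to Y$, a morphism $f:W\to X$, functions $y_i$ on $Y$ and units $u_i$ on $W$ such that $f^*t_i=u_iy_i$.

The rule $d\log t_i\mapsto d\log u_i$ defines a map $df:T_w(W/Y)\to T_{f(w)}$. A geometric point $w$ above $\operatorname{Supp}R$ is *transversal* if no nonzero element of $L(G)_{f(w)}$ vanishes on the image of $df$.

**Theorem 2.5.** *Consider a logarithmic family and morphisms*
$$Y_3\xrightarrow{\,j\,}Y_2\xrightarrow{\,\iota\,}Y_1\xrightarrow{\,g\,}Y,$$
*where $\iota$ is an open immersion and $Y_3$ is the locus of $Y_2$ where the $y_i$ are invertible. Denote their base changes to $W$ by the same letters. Then, for every sheaf $\mathcal G$ on $Y_3$, the complex*
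$$Rg_*\,\iota_!\,j_*(f^*G\otimes\mathcal G)$$
*vanishes at every transversal point. The same holds with $G^\vee$ in place of $G$.*

*Proof.* Transversality is an open condition on $f^{-1}(\operatorname{Supp}R)$, because the projectivization of $L(G)$ is proper over $X$. We may thus assume that every point above $\operatorname{Supp}R$ is transversal.

Let $\nu:Y'\to Y$ be the finite covering defined by $s_i^{m_i}=y_i$. A prime denotes base change along $\nu$. The functions $(f,u,s)$ define a morphism $W'\to X'$ over $Y'\to\mathbb A^n$. Hence $E=Q(W'/Y',\varpi)$ is a correspondence on $W'$ over $Y'$.

On any base change of $W'$ over $Y'$, a sheaf with a transport vanishes where $\varpi$ does. Indeed, let $w$ be such a point. Both $q_1$ and $q_2$ contract $T_w(W/Y)$ to $w$, and $c$ induces $df$ on this space. By Proposition 1.4 (1) and transversality, Lemma 2.3 applies to the stalk at $w$.

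Put
$$\mathcal N=\iota_!j_*(f^*G\otimes\mathcal G),\qquad\mathcal N'=\iota'_!j'_*\nu^*(f^*G\otimes\mathcal G).$$
By Lemma 2.2, the sheaves $\mathcal N'$ and $R^ig'_*\mathcal N'$ have transports, so they vanish on $\{\varpi=0\}$. Since $\mathcal N\subset\nu_*\mathcal N'$, the sheaf $\mathcal N$ vanishes above $\operatorname{Supp}R$.

Away from $\operatorname{Supp}R$, the map $\nu$ is, up to a universal homeomorphism, a torsor under $\Gamma=\prod\mu_{m_i}(\overline k)$. Here we use that $m_i=1$ when $r_i=0$. Therefore $\nu^*\mathcal N=\mathcal N'$, and the cochain complex $C^\bullet(\Gamma,\nu_*\mathcal N')$ is a resolution of $\mathcal N$. Its terms are finite sums of copies of $\nu_*\mathcal N'$. The complex $Rg_*\nu_*\mathcal N'=\nu_*Rg'_*\mathcal N'$ vanishes above $\operatorname{Supp}R$, hence so does $Rg_*\mathcal N$.

The proof used only Proposition 1.4, so it applies to $G^\vee$. ∎

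**Remark 2.6.** For rank one clean sheaves which are wild along every component, the equality $j_!G=Rj_*G$ is proved with dilatations in [Yat22]. Non-logarithmic local acyclicity statements, under a non-degeneracy hypothesis, are in [Sai17a].

## 3. Characteristic class and logarithmic diagonal

From now on $F$ is clean. Put $\mathcal M=j_*H$ on $P$. There is a trace map
$$\operatorname{tr}:\delta^*\mathcal M\to j_*\mathcal End(F)\to j_*\Lambda=\Lambda.$$

### 3.1. The local situation

Étale locally on $X$, we have a chart and a decomposition $F=\bigoplus F_a$ into isoclinic clean sheaves with conductors $R_a$. We call this the *local situation*. Then
$$\mathcal M=\bigoplus\mathcal M_{ab},\qquad \mathcal M_{ab}=j_*(p_1^*F_a\otimes p_2^*F_b^\vee).$$
We say that $F_a$ is *wild at $x$* if $x\in\operatorname{Supp}R_a$, and *tame at $x$* otherwise.

A *Kummer sheaf* is a locally constant sheaf on a split torus which is trivialized by the $m$-th power map for some $m$ prime to $p$. By Abhyankar's lemma [SGA1, XIII], if $F_a$ is tame at $x$, it is étale locally near $x$ the pull-back by $t$ of a Kummer sheaf.

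**Lemma 3.1.** *If $F_a$ and $F_b$ are tame at $x$, then $\mathcal M_{ab}\simeq p_2^*j_*\mathcal Hom(F_b,F_a)$ étale locally near $\delta(x)$.*

*Proof.* The units $w_i$ have $m$-th roots étale locally. Thus $p_1^*F_a\simeq p_2^*F_a$ near $\delta(x)$. We conclude by smooth base change along $p_2$. ∎

### 3.2. The class of the identity

**Proposition 3.2.** *The complex $\delta^!\mathcal M(d)[2d]$ has no cohomology in negative degrees, and its $\mathcal H^0$ is $j_*\mathcal End(F)$. In particular, $\mathrm{id}\cup[\Delta]$ extends to a unique class*
$$v_F\in H^{2d}_{\delta(X)}(P,\mathcal M(d)).$$

*Proof.* We may work in the local situation and treat each $\mathcal M_{ab}$ separately. Let $\iota:X^\circ\to X$ be the complement of $\operatorname{Supp}(R_a+R_b)$. We also write $\iota$ for its base change to $P$.

Each projection $P\to X$ defines a logarithmic family, with $f$ the other projection, and $df$ is bijective. By Theorem 2.5 for $F_a$ and for $F_b^\vee$, the complex $R\iota_*\iota^*\mathcal M_{ab}$ vanishes above $X\setminus X^\circ$. Since $\iota_*\iota^*\mathcal M_{ab}=\mathcal M_{ab}$, we get $\mathcal M_{ab}=R\iota_*\iota^*\mathcal M_{ab}$.

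Over $X^\circ$, Lemma 3.1 and relative purity show that $\delta^!\mathcal M_{ab}(d)[2d]$ is a sheaf, equal to $j_*$ of its restriction to $U$. Hence
$$\delta^!\mathcal M_{ab}(d)[2d]=R\iota_*\,j_*\mathcal Hom(F_b,F_a),$$
which proves the proposition. ∎

### 3.3. Comparison with the characteristic class

We recall a form of the standard contraction principle.

**Lemma 3.3.** *Let $\pi:\mathbb A^1\times Y\to Y$ be the projection, and let $K\in D^+(\mathbb A^1\times Y)$. Let $\nu:\mathbb G_m\times Y\to\mathbb G_m\times Y$ be the $m$-th power map, with $m$ prime to $p$. If $\nu^*K$ is pulled back from $Y$, then $R\pi_*K\simeq K|_{0\times Y}$.*

*Proof.* We must show that $R\pi_*j_!j^*K=0$, and we may assume that $K$ is a sheaf. Write $\nu^*K=j^*\pi^*K_0$. The sheaf $j^*K$ has a resolution by finite sums of copies of $\nu_*\nu^*K$. Since $\nu$ extends to a finite map of $\mathbb A^1\times Y$, we are reduced to $R\pi_*j_!j^*\pi^*K_0=0$. This is homotopy invariance. ∎

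Let $\mathcal M^+$ be the extension by zero of $\mathcal M$ to $P^+$.

**Proposition 3.4.** *In a neighbourhood of the diagonal, $Rg_*\mathcal M^+$ vanishes on $D\times X$.*

*Proof.* It suffices to show, in the local situation, that $Rg_*\mathcal M^+_{ab}$ vanishes at every point $(x_0,x_0')$ with $x_0\in D$.

Assume that $F_a$ is wild at $x_0$. Consider the logarithmic family
$$W=X\times X\times\mathbb G_m^n\longrightarrow Y=\mathbb A^n\times X,\qquad(x,x',u)\mapsto(t(x)/u,\,x'),$$
with $f(x,x',u)=x$. The map $df$ is bijective. Put $Y_1=\{(y,x',w'):y_i=w_i't_i(x')\}$, and let $Y_2$ be the locus where the $w_i'$ are invertible. Setting $w=uw'$ identifies $W\times_YY_1$ with $P^+\times\mathbb G_m^n$. By smooth base change, the complex of Theorem 2.5 with $G=F_a$ and $\mathcal G=F_b^\vee$ is the pull-back of $Rg_*\mathcal M^+_{ab}$. This gives the vanishing.

Assume that $F_b$ is wild at $x_0'$. We argue in the same way with the map $(x,x',u)\mapsto(x,t(x')/u)$, with $f(x,x',u)=x'$, and with $Y_1=\{(x,y,w'):t_i(x)=w_i'y_i\}$.

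In the remaining case, smooth base change reduces us to $X=\mathbb A^n$, with $p_1^*F_a\otimes p_2^*F_b^\vee$ replaced by a Kummer sheaf. Then $P^+$ is the affine space with coordinates $(w,t')$. Choose $i$ with $t_i(x_0)=0$. Let $\lambda\in\mathbb G_m$ multiply $t_i$ and $w_i$ by $\lambda^m$ and fix the other coordinates. The Kummer sheaf is equivariant, hence so are $\mathcal M^+_{ab}$ and $Rg_*\mathcal M^+_{ab}$.

By Lemma 3.3, the restriction of $Rg_*\mathcal M^+_{ab}$ to $\{t_i=0\}$ is $R(\pi g)_*\mathcal M^+_{ab}$, where $\pi$ forgets $t_i$. The map $\pi g$ factors through the projection which forgets $w_i$. By Lemma 3.3 again, the direct image of $\mathcal M^+_{ab}$ under that projection is its restriction to $\{w_i=0\}$, which is zero. ∎

**Theorem 3.5.** *We have $C(j_!F)=\operatorname{tr}(\delta^*v_F)$.*

*Proof.* Observe that $g^{-1}(U\times X)=U\times U$. By §1.3 and Proposition 3.4, we thus have $\mathcal K\simeq Rg_*\mathcal M^+(d)[2d]$ near $\Delta$. The class $v_F$ defines an element of
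$$H^{2d}_{g^{-1}\Delta}(P^+,\mathcal M^+(d))=H^0_\Delta(X\times X,\mathcal K)=\operatorname{End}(j_!F).$$
This element restricts to the identity on $U$, so it is the identity.

The composite $\Delta^*\mathcal K\to\delta^*\mathcal M(d)[2d]\to\Lambda(d)[2d]$ agrees over $U$ with the trace of §1.3. Its source is an extension by zero from $U$, so the two maps are equal. ∎

## 4. Localization in the logarithmic cotangent bundle

### 4.1. Localization by vanishing cycles

Let $\rho:\widetilde{\mathbb G}_m\to\mathbb A^1$ be the limit of the maps $\mathbb G_m\to\mathbb A^1$, $z\mapsto z^{\ell^r}$. For a function $h$ on a scheme $W$, put $\Psi_h=R\rho_*\rho^*$, where $\rho$ is pulled back to $W$ along $h$. This variant of nearby cycles is defined over $k$.

**Definition 4.1.** A *test datum* consists of:

- a morphism $\delta:B\to W$ and a function $h$ on $W$ with $h\delta=0$;
- a sheaf $\mathcal N$ on $W$ and a class $v\in H^{2d}_{\{h=0\}}(W,\mathcal N(d))$;
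- a morphism $\tau:\delta^*\mathcal N\to\Lambda$.

A closed subset $Z\subset B$ is *admissible* if $\mathcal N\to\Psi_h\mathcal N$ is an isomorphism at every point of $\delta(B\setminus Z)$.

Choose a distinguished triangle $\Phi\to\mathcal N\to\Psi_h\mathcal N\to$. Since $\rho^*\Lambda_{\{h=0\}}=0$, the morphism $v:\Lambda_{\{h=0\}}\to\mathcal N(d)[2d]$ lifts uniquely to $\Phi(d)[2d]$. If $Z$ is admissible, then $\delta^*\Phi$ is supported on $Z$. Hence $\delta^*\Phi\to\delta^*\mathcal N\to\Lambda$ lifts uniquely to $R\underline\Gamma_Z\Lambda$. Composing the two lifts gives a class
$$\mu\in H^{2d}_Z(B,\Lambda(d)).$$

**Lemma 4.2.** *The class $\mu$ is linear in $v$ and in $\tau$, and its image in $H^{2d}(B,\Lambda(d))$ is $\tau(\delta^*v)$.*

*Consider a second test datum, written with primes. Let $\gamma:W'\to W$ and $\beta:B'\to B$ satisfy $\gamma\delta'=\delta\beta$ and $h'=h\gamma$. Let $\gamma^*\mathcal N\to\mathcal N'$ be a morphism compatible with $v,v'$ and with $\tau,\tau'$. If $Z'$ is admissible and contains $\beta^{-1}Z$, then*
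$$\mu'=\beta^*\mu\quad\text{in }H^{2d}_{Z'}(B',\Lambda(d)).$$
*The same holds after reduction if the second datum has coefficients in a quotient of $\Lambda$.*

*Proof.* The first assertions follow from the construction. For the others, complete $\gamma^*\mathcal N\to\mathcal N'$ and the base change map $\gamma^*\Psi_h\mathcal N\to\Psi_{h'}\mathcal N'$ to a morphism of triangles. By uniqueness, this morphism is compatible with both lifts. ∎

**Lemma 4.3.** *Let $q:W\to Y$ be such that $(q,h)$ is smooth at a point $w$ with $h(w)=0$. Assume that $\mathcal N$ is étale locally near $w$ a pull-back from $Y$. Then $\mathcal N\to\Psi_h\mathcal N$ is an isomorphism at $w$.*

*Proof.* By smooth base change, we may assume that $W=Y\times\mathbb A^1$. By relative purity, each finite level of $\rho$ contributes $\mathcal N_w$ in degree $0$ and $\mathcal N_w(-1)$ in degree $1$. In degree $1$ the transition maps are multiplication by $\ell$, so the colimit is zero. ∎

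**Lemma 4.4.** *Let $W=\mathbb A^d\times\mathbb A^d$, with coordinates $(a,\eta)$. Take $B=\{a=0\}$, $h=\sum a_i\eta_i$, $\mathcal N=\Lambda$, $v=[a=0]$ and $\tau=\mathrm{id}$. Then $\{\eta=0\}$ is admissible and $\mu=(-1)^d[\eta=0]$.*

*Proof.* Admissibility follows from Lemma 4.3, so $\mu=c\,[\eta=0]$ with $c\in\Lambda$. The same datum makes sense on $V\times_ZV^\vee$, for any vector bundle $V$ of rank $d$ on a smooth scheme $Z$. By local triviality and Lemma 4.2, its class is $c$ times the zero section of $V^\vee$. Forgetting supports gives $c_d(V)=c\cdot c_d(V^\vee)$. Now take $V=\mathcal O(1)^d$ on $\mathbb P^d$. ∎

### 4.2. The cycle attached to a clean sheaf

The scheme $P$ is smooth and separated, so it has an ample family of line bundles. By the Jouanolou–Thomason device [Wei89, 4.4], there is a torsor $\widetilde P\to P$ under a vector bundle with $\widetilde P$ affine.

Let $\widetilde X\subset\widetilde P$ be the inverse image of $\delta(X)$, with ideal $\mathcal I$. Since $\widetilde P$ is affine, the canonical surjection $p_2^*\Omega\to\mathcal I/\mathcal I^2$ lifts to a map $\varphi:p_2^*\Omega\to\mathcal I$. We obtain a test datum by setting
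$$W=\widetilde P\times_{X,p_2}T^*,\qquad B=\widetilde X\times_XT^*,\qquad h(z,\eta)=\varphi(\eta)(z),$$
and pulling back $\mathcal M$, $v_F$ and $\operatorname{tr}$.

**Proposition 4.5.** *In the local situation, the inverse image in $B$ of $\sigma(X)\cup\bigcup_aL(F_a)$ is admissible.*

*Proof.* Trivialize $T^*$, so that $W=\widetilde P\times\mathbb A^d$. Let $w\in B$ lie above a covector $(x,\eta)$ outside the given set. We treat each $\mathcal M_{ab}$ separately.

At $w$, the differential of $h$ is the conormal vector $\eta$, which is nonzero. Hence the two maps
$$(p_2,\eta,h),\ (p_1,\eta,h):W\longrightarrow Y=X\times\mathbb A^d\times\mathbb A^1$$
are smooth at $w$. If $F_a$ and $F_b$ are tame at $x$, we conclude by Lemmas 3.1 and 4.3.

Assume that $F_a$ is wild at $x$. The first map defines a logarithmic family near $w$, with $f=p_1$. The image of $df$ is $\ker\eta$, so $w$ is transversal for $F_a$. Apply Theorem 2.5 with $Y_1=Y_2=Y$, and then with $Y_1=Y_2$ the pull-back to $Y$ of a finite level of $\rho$. It shows that $\mathcal M_{ab}$ and $\Psi_h\mathcal M_{ab}$ both vanish at $w$.

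If $F_b$ is wild at $x$, use the second map and $F_b^\vee$. ∎

Cover $X$ by finitely many local situations. We get a closed subset $Z\subset T^*$ of dimension at most $d$ whose inverse image in $B$ is admissible. The map $B\to T^*$ is a torsor under a vector bundle, so it induces isomorphisms on cohomology with supports. By semi-purity, the class of our test datum is a $d$-cycle on $T^*$ with coefficients in $\Lambda$. We denote it by $\mu(F)$. Theorem 3.5 and Lemma 4.2 give:

**Corollary 4.6.** *We have $C(j_!F)=(\mu(F),[\sigma])$.*

## 5. Computation of the multiplicities

Theorem 0.1 follows from Corollary 4.6 and the next statement.

**Theorem 5.1.** *For every choice of $\widetilde P$ and $\varphi$, we have $\mu(F)=CC(F)$ as cycles with coefficients in $\Lambda$.*

### 5.1. Reduction to a single line

By Lemma 4.2, we may assume that $k$ is algebraically closed and work étale locally on $X$. When $X$ is affine, so is $P$, and $\widetilde P\to P$ has a section. Pulling back along it, we may assume that $\widetilde P=P$.

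Locally on $U$, the sheaf $F$ is constant, and $v_F$ is the image of $[\delta(X)]$ under $\mathrm{id}:\Lambda\to H$. Near $\delta(X)$, the datum with sheaf $\Lambda$ is a pull-back of that of Lemma 4.4, with $\tau$ multiplied by $\operatorname{rk}F$. Thus the coefficient of $[\sigma]$ in $\mu(F)$ is $(-1)^d\operatorname{rk}F$.

The fibres of each $L(F_a)$ are finite unions of lines. Every other component of $\mu(F)$ therefore dominates a component of $D$. We may thus work near the generic point of a smooth irreducible divisor $D=\{t=0\}$.

The inertia group there fixes each line $L_\chi$. After étale localization, $F$ is consequently a sum of a tame sheaf and of isoclinic sheaves all of whose characters define the same line. These summands are clean after shrinking $X$. By Lemma 4.2 and the uniqueness of $v_F$, the cycle $\mu(F)$ is additive. By Proposition 4.5, the tame summand contributes only to the zero section.

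We are left with an isoclinic clean sheaf $F=G$ of slope $r>0$ with a single line. After localizing again, $L(G)$ is the closure $\overline L$ of this line, and the field of definition of the line is purely inseparable over $k(D)$, of some degree $q$. We have
$$\mu(G)=(-1)^d\big(\operatorname{rk}G\cdot[\sigma]+c\,[\overline L]\big)$$
with $c\in\Lambda$. We must prove that $c=r\cdot\operatorname{rk}G/q$.

### 5.2. Computation after a ramified base change

Choose $m\ge1$ such that $N=mr$ is an integer. Complete $t$ to a system of étale coordinates. Adjoin an $m$-th root $s$ of $t$ and sufficiently high $p$-power roots of the other coordinates. This gives a finite flat map $b:S\to X$, with $S$ smooth, such that our line is defined over the function field of $D_S=\{s=0\}$.

We freely replace $S$ by étale neighbourhoods of the generic point of $D_S$. Choose a basis $\omega_1,\dots,\omega_d$ of $b^*\Omega$ such that $\omega_1$ spans the line along $D_S$. Let $\eta_1,\dots,\eta_d$ be the corresponding coordinates on $b^*T^*$. The inverse image of $\overline L$ is supported on
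$$L=\{s=\eta_2=\dots=\eta_d=0\}.$$

**Proposition 5.2.** *We have $b^*\mu(G)=(-1)^d\operatorname{rk}G\cdot([\sigma]+N[L])$.*

*Proof.* Put $z_i=\varphi(\omega_i)$ on $P\times_{X,p_2}S$, and let $f=p_1$. Let $V$ be an open neighbourhood of the section $\delta(S)$ on which $z:V\to S\times\mathbb A^d$ is étale with zero locus $\delta(S)$.

The relative curve $(z_2,\dots,z_d):V\to S\times\mathbb A^{d-1}$ is a logarithmic family with $y=s^m$. It is transversal along $\delta(D_S)$, since $\omega_1=dz_1$ there. Shrinking $V$, we may assume that it is transversal at every point of $\{s=0\}$.

By Theorem 2.5, we have $\mathcal M=j_!H$. The pulled-back test datum on $V\times\mathbb A^d$ therefore has sheaf $j_!H$, where now $H=f^*G\otimes b^*G^\vee$, and function $h=\sum\eta_iz_i$.

*Step 1: deformation to a product.* Put
$$\widetilde V=\{(x,\lambda,a_2,\dots,a_d)\in V\times\mathbb A^1\times\mathbb A^{d-1}: z_i(x)=\lambda a_i\text{ for }i\ge2\}.$$
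This is a base change of the above relative curve. It is smooth over $S\times\mathbb A^1$, with coordinates $(z_1,a_2,\dots,a_d)$. Theorem 2.5 gives $j_!H=Rj_*H$ on $\widetilde V$ and on each fibre of $\lambda$. Hence the class $\mathrm{id}\cup[z_1=a_2=\dots=a_d=0]$, defined where $s\ne0$, extends uniquely to a class $v$ with coefficients in $j_!H$ and support in this section.

Together with $h=\eta_1z_1+\sum_{i\ge2}\eta_ia_i$ and the trace, this is a test datum. We claim that $(\sigma\cup L)\times\mathbb A^1$ is admissible. Where $s\ne0$ and $\eta\ne0$, this is Lemma 4.3. Where $s=0$ and $\eta\notin L$, the form $\omega_1=dz_1$ is nonzero on $\ker\eta$, so Theorem 2.5 applies as in Proposition 4.5. The same argument works on each fibre of $\lambda$.

The class of this datum is a combination of $[\sigma\times\mathbb A^1]$ and $[L\times\mathbb A^1]$. By Lemma 4.2, the data at $\lambda=1$ and $\lambda=0$ have the same class. The first is $b^*\mu(G)$. The second datum lives on $C\times\mathbb A^{d-1}$, where
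$$C=\{z_2=\dots=z_d=0\}\subset V,$$
and its sheaf is pulled back from $C$.

*Step 2: a dilatation of $C$.* Put $C'=\{(x,a_1)\in C\times\mathbb A^1:z_1(x)=s^Na_1\}$. This scheme is smooth over $S$ and isomorphic to $C$ where $s\ne0$. Its divisor $\Theta=\{s=0\}$ is $D_S\times\mathbb A^1$. Let $\mathcal M'=j_*H$ on $C'$. We claim that, after shrinking $S$,
$$H^*_\Theta(C',\mathcal M')=0.\tag{5.3}$$

The functions $(f,\ f^*t/s^m,\ s)$ define a map from $C'$ to the scheme $X'$ of §1.6. Modulo $s^N$, it factors through $S$. It thus induces a morphism $C'\times_SC'\to Q$, which makes $C'\times_SC'$ a correspondence on $C'$ over $S$. Above a geometric point of $D_S$, this morphism is
$$(a_1,a_1')\longmapsto(a_1-a_1')\,df(\partial/\partial z_1).$$

Let $K$ be the restriction of some $R^ej_*H$ to the fibre $\mathbb A^1$ above this point. By Lemma 2.2, it carries a transport on $\mathbb A^1\times\mathbb A^1$. Push this pairing forward along the difference map. By smooth base change, we obtain on the line spanned by $df(\partial/\partial z_1)$ a pairing
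$$\mathcal A\otimes H^i(\mathbb A^1,K)\longrightarrow H^i(\mathbb A^1,K)$$
in which the identity section of $\mathcal A$ acts as the identity at the origin. No element of $\Sigma$ vanishes on this line. Lemma 2.3 gives $H^i(\mathbb A^1,K)=0$ for all $i$.

By generic base change [SGA4½, Th. finitude, 1.9], we may shrink $S$ so that all the sheaves $R^ej_*H|_\Theta$ have zero derived direct image on $D_S$. The local cohomology sheaves of $\mathcal M'$ along $\Theta$ are the $R^ej_*H|_\Theta$ with $e\ge1$. This proves (5.3).

*Step 3: comparison with the constant sheaf.* Let $\gamma:C'\times\mathbb A^{d-1}\to C\times\mathbb A^{d-1}$ be the projection, and let $\varepsilon$ be the section $a_1=\dots=a_d=0$. Restrict $C'\times_SC'\to Q$ to $a_1'=0$. Proposition 1.4 then shows that the identity of $G$ extends to a section $e'$ of $\varepsilon^*\mathcal M'$.

The image of $\gamma^*v$ under $j_!H\to\mathcal M'$ has support in $\varepsilon(S)\cup(\Theta\times0)$. Where $s\ne0$, it agrees with $e'\cup[\varepsilon(S)]$. The difference thus comes from
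$$H^{2d}_{\Theta\times0}(C'\times\mathbb A^{d-1},\mathcal M'(d))=H^2_\Theta(C',\mathcal M'(1)),$$
which is zero by (5.3).

We now have a test datum with sheaf $\mathcal M'$, class $e'\cup[\varepsilon(S)]$ and function
$$h\gamma=s^N\eta_1a_1+\sum_{i\ge2}\eta_ia_i.$$
The set $\sigma\cup L$ is admissible by Lemma 4.3. Indeed, if $\eta_i\ne0$ for some $i\ge2$, we use the projection to $C'$. If $s\eta_1\ne0$, the sheaf is locally constant and $h\gamma$ is smooth. By Lemma 4.2, the class of this datum is still $b^*\mu(G)$.

Étale locally along $\varepsilon$, the section $e'$ extends to a morphism $\Lambda\to\mathcal M'$, and $\operatorname{tr}(e')=\operatorname{rk}G$. By Lemma 4.2, we may replace $\mathcal M'$ by $\Lambda$, with $v=[a=0]$ and $\tau=\operatorname{rk}G$. Up to the factor $\operatorname{rk}G$, this is the pull-back of the datum of Lemma 4.4 along $\eta\mapsto(s^N\eta_1,\eta_2,\dots,\eta_d)$. Therefore
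$$b^*\mu(G)=(-1)^d\operatorname{rk}G\cdot[s^N\eta_1=\eta_2=\dots=\eta_d=0]=(-1)^d\operatorname{rk}G\cdot([\sigma]+N[L]).\qquad∎$$

### 5.3. End of the proof of Theorem 5.1

We have $b^*[\overline L]=mq\,[L]$. Put $c_0=r\cdot\operatorname{rk}G/q\in\mathbb Z[1/p]$. Since $q$ is invertible in $\Lambda$, Proposition 5.2 gives
$$m(c-c_0)=0.$$
The prime $\ell$ may divide $m$, so we lift the coefficients before cancelling it.

Write $\Lambda$ as a quotient of a local algebra $A$ which is finite and flat over $\mathbb Z_\ell$. Let $\ell^a$ annihilate $\Lambda$, and put $\widetilde\Lambda=A/m\ell^aA$. Every element of $\widetilde\Lambda$ killed by $m$ maps to zero in $\Lambda$.

The inertia group at the generic point of $D$ has $\ell$-cohomological dimension $1$. The kernel of $GL_{\operatorname{rk}G}(\widetilde\Lambda)\to GL_{\operatorname{rk}G}(\Lambda)$ is a finite $\ell$-group. By [Ser94, I.3.4], the representation defined by $G$ lifts to $\widetilde\Lambda$. After étale localization, we get a lift $\widetilde G$ of $G$.

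The wild inertia group is pro-$p$, so $\widetilde G$ has the same slope and the same characters as $G$. It is clean after shrinking $X$. Let $\tilde c\in\widetilde\Lambda$ be its multiplicity. By Lemma 4.2, $\tilde c$ reduces to $c$. Proposition 5.2 for $\widetilde G$ gives $m(\tilde c-c_0)=0$. Hence $c=c_0$. This proves Theorem 5.1 and Theorem 0.1. ∎

## 6. Formula for the Euler–Poincaré characteristic

In this section $k$ is algebraically closed and $X$ is proper.

### 6.1. Intersection with the zero section

The numbers $s_Z(\alpha)$ of the introduction are well defined. Indeed, on a strict localization of $X$ there is no nonzero morphism between isoclinic sheaves with different conductors. So the total rank of the summands with a given conductor does not depend on the decomposition. A decomposition at a point also serves at nearby points, so $s_Z(\alpha)$ is locally constant along $Z$.

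**Proposition 6.1.** *For a clean sheaf $F$, the number $(-1)^d\deg(CC(F),[\sigma])$ equals the right-hand side of the formula of Theorem 0.2.*

*Proof.* The zero section contributes $\operatorname{rk}F\cdot\deg c_d$.

Fix $i$. Let $m$ be a common denominator of all the slopes of $F$. Let $\pi:D'\to D_i$ be the normalization of $D_i$ in a finite extension of $\kappa_i$ over which all the $\operatorname{rsw}(\chi)^m$ are defined. These are rational sections of $\pi^*\operatorname{Sym}^m\Omega(mr_\chi D_i)$.

Let $y$ be a geometric point of $D'$, and write $F=\bigoplus F_a$ near $\pi(y)$. The strict localization of $D'$ at $y$ is integral. We use its generic point to compare this decomposition with the decomposition by characters at $\xi_i$.

Suppose that $\chi$ occurs in $F_a$. By Proposition 1.4, the section $t^{mR_a}\operatorname{rsw}(\chi)^m$ is regular and nonzero at $y$, because $\Sigma$ is finite and avoids the zero section. Hence $L_\chi$ extends to a line subbundle $\mathcal L_\chi\subset\pi^*\Omega$, and with rational coefficients
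$$-c_1(\mathcal L_\chi)=r_\chi\,\pi^*D_i+\sum_{l\ne i}\rho_{\chi,l}\,\pi^*D_l.$$
Here $\rho_{\chi,l}$ is the locally constant function on $\pi^{-1}(D_l)$ whose value at $y$ is $r_{a,l}$.

The excess intersection formula gives
$$(CC_i(F),[\sigma])=\frac1{\deg\pi}\sum_\chi r_\chi\operatorname{rk}(M_\chi)\sum_{e=1}^dc_{d-e}\cap\pi_*\big((-c_1(\mathcal L_\chi))^{e-1}\cap[D']\big).$$

Expand the power. Its terms are indexed by the $\alpha$ with $|\alpha|=e$ and $\alpha_i\ge1$, the exponent of $D_i$ being $\alpha_i-1$. The term indexed by $\alpha$ has multinomial coefficient $(e-1)!\,\alpha_i/\alpha!$ and is a class on $\pi^{-1}(D_I)$. Above a component $Z$ of $D_I$, we have
$$\sum_\chi\operatorname{rk}(M_\chi)\,r_\chi^{\alpha_i}\prod_{l\in I,\ l\ne i}\rho_{\chi,l}^{\alpha_l}=s_Z(\alpha).$$
By the projection formula, the contribution of $(i,\alpha,Z)$ is
$$\frac{(e-1)!\,\alpha_i}{\alpha!}\,s_Z(\alpha)\;c_{d-e}\prod_{l\in I}D_l^{\alpha_l-1}\cap[Z].$$
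Summing over $i\in I$ gives the coefficient $e!/\alpha!$. ∎

### 6.2. Proof of Theorem 0.2

The slopes, the characters and the ranks of the $M_\chi$ depend only on the action of a pro-$p$ group. They are therefore the same for all the reductions $F/\ell^a$, and so is the characteristic cycle.

By the Lefschetz–Verdier formula [SGA5, III], the trace of $C(j_!(F/\ell^a))$ is $\chi_c(U,F)$ modulo $\ell^a$. By Theorem 0.1 and Proposition 6.1, the two sides of the formula are elements of $\mathbb Z[1/p]$ which agree modulo $\ell^a$ for every $a$. They are thus equal. ∎

**Remark 6.2.** For a clean sheaf with finite coefficients, the same argument proves the formula of Theorem 0.2 as an equality in $\Lambda$.
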